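\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Och}{\Omega^{\mathrm{ch}}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\vac}{|0\rangle}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\gr}{\operatorname{gr}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}
\title[$N=4$ vertex algebras of Coxeter groups]{Small $N=4$ vertex algebras of Coxeter groups\\ and their Zhu $C_2$-algebras}
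\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We treat two questions on the vertex algebras $\W_\Gamma$ that Bonetti, Meneghelli and Rastelli attached conjecturally to finite Coxeter groups. First, we prove their free field conjecture for every irreducible Coxeter group $\Gamma$, with degrees $p_1,\dots,p_r$. We construct $\W_\Gamma$ as the joint kernel of super screening operators on $r$ copies of the $\beta\gamma bc$-system. We show that it is simple, and that it is generated by the small $N=4$ algebra of central charge $-3\sum(2p_\ell-1)$ and one short multiplet for each remaining basic invariant. Second, we show that $(\h\oplus\h^*)/\Gamma$ is the normalization of an irreducible component of its associated variety. Assuming finite strong generation, we show that there is no other component.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{SUSY vertex algebras and screening operators}
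A supersymmetry of a vertex superalgebra is an odd derivation $D$ with $D^2=\partial$ \cite{HK}. It need not be visible in the definition of the algebra. Genra, Song and Suh \cite{GSS}, building on \cite{Song}, found one on the principal W-algebra of each basic Lie superalgebra with a principal $\mathfrak{osp}(1|2)$. They placed two vertex algebras in the same free field algebra and identified them by noticing that the ordinary screening operators are super residues of superfields.

We apply this idea to a family of vertex algebras whose very existence is the problem. The superfields will be the linear coordinates on a reflection representation, regarded as multivalued functions on its quotient.

\subsection{Vertex algebras of Coxeter groups}
Let $\Gamma$ be an irreducible finite Coxeter group with complexified reflection representation $\h$ and degrees $2=p_1,\dots,p_r$. Let $\F$ be the tensor product of $r$ $\beta\gamma bc$-systems, with $\beta_\ell$ of weight $p_\ell/2$. Guided by the correspondence between four-dimensional superconformal theories and vertex algebras \cite{BLL}, Bonetti, Meneghelli and Rastelli made a proposal whose free field part reads as follows.

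\begin{conj}[\cite{BMR}]\label{conj}
There is a vertex subalgebra $\W_\Gamma\subset\F$ with these properties.
\begin{enumerate}
\item It contains the small $N=4$ superconformal algebra of central charge $c=-3\sum_\ell(2p_\ell-1)$, with $J^+=\beta_1$. It is generated by this algebra and $\beta_2,\dots,\beta_r$, which are short superprimary fields of weight and spin $p_\ell/2$.
\item It is simple.
\item It is a joint kernel of screening operators.
\end{enumerate}
\end{conj}

For a Weyl group, $\W_\Gamma$ is their candidate for the vertex algebra of $N=4$ super Yang--Mills theory. The rank one case is due to Adamovi\'c \cite{Ad}. The conjecture is supported in \cite{BMR} by explicit computations for dihedral groups and for several groups of rank $3$ and $4$. For symmetric groups, Arakawa, Kuwabara and M\"oller \cite{AKM} constructed an $N=4$ vertex algebra with the predicted central charge, free field realization and associated variety, using Hilbert schemes. See \cite{CSYZ} for related constructions on quiver varieties. To our knowledge, there was no construction for $B_n$ and $D_n$ in general, or for $E_6,E_7,E_8,F_4,H_4$. We also know no proof of (2) and (3) for a family of unbounded rank.

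\subsection{Associated varieties}
The associated variety of a vertex algebra $V$ is the reduced spectrum of Zhu's Poisson algebra $\overline V=V/C_2(V)$. It is expected to be the Higgs branch of the four-dimensional theory \cite{BR}. Accordingly, a further prediction of \cite{BMR} is that the associated variety of $\W_\Gamma$ is
$$\cM=(\h\oplus\h^*)/\Gamma.$$

\subsection{Outline and main results}
In Section \ref{sec:free} we identify $\F$ with the chiral de Rham complex of $\h/\Gamma$ and define $\W_\Gamma$ by super screening operators. In Section \ref{sec:N4} we find its $N=4$ structure. The missing current is a chiral version of the Calogero--Moser operator, given by the closed formula \eqref{eq:Jminus}. In Section \ref{sec:vs} we compare the kernel with the subalgebra generated by the expected fields. In \cite{GSS} the comparison is made at generic level and extended by continuity. Here there is no parameter, and we use simplicity instead.

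\begin{thm}[Theorems \ref{thm:N4} and \ref{thm:main}, Proposition \ref{prop:short}]
Conjecture \ref{conj} holds for every irreducible finite Coxeter group. Moreover, $\W_\Gamma$ is $\frac12\Z_{\geq0}$-graded with finite-dimensional weight spaces, and its weight zero space is $\C$.
\end{thm}

Section \ref{sec:Zhu} concerns the $C_2$-algebra.

\begin{thm}[Theorems \ref{thm:comp} and \ref{thm:irr}]
The associated variety of $\W_\Gamma$ has an irreducible component with normalization $\cM$. In types $A_n$, $B_n$, $D_n$, $I_2(p)$ this component is $\cM$ itself. If $\W_{\Gamma'}$ is finitely strongly generated for every irreducible parabolic subgroup $\Gamma'\subseteq\Gamma$, it is the only component.
\end{thm}

We do not prove finite strong generation. Thus the prediction on the associated variety is only partly established here, and for symmetric groups \cite{AKM} says more about it. We do not treat the $N=2$ algebras that \cite{BMR} attaches to non-real reflection groups.

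\section{Free fields and super screening operators}\label{sec:free}

\subsection{Definitions}
Let $\Gamma$ be a finite reflection group of a Euclidean space with complexification $\h$. We fix real orthonormal coordinates $x=(x_1,\dots,x_r)$ and identify $\h^*$ with $\h$. Let $\Phi_+$ be the set of positive roots, of length one, and put
$$\nu=|\Phi_+|,\qquad x_\alpha=\alpha\cdot x,\qquad \delta=\prod_{\alpha\in\Phi_+}x_\alpha,\qquad w=\nabla\log\delta=\sum_{\alpha\in\Phi_+}\frac{\alpha}{x_\alpha}.$$
Let $\h^\circ=\{\delta\neq0\}$ and $X=\h/\Gamma$, and let $P_1,\dots,P_r$ be basic invariants of degrees $p_\ell$. We use the following classical facts \cite[Chapter 3]{Hum}. The Jacobian of the $P_\ell$ is a nonzero multiple of $\delta$, and $\sum(p_\ell-1)=\nu$. The anti-invariant polynomials form the space $\delta\,\C[\h]^\Gamma$; in particular $\nabla^2\delta=0$.

The definitions of this section make sense for every such $\Gamma$. Unless we say otherwise, $\Gamma$ is irreducible and nontrivial, and $P_1=\frac12x\cdot x$.

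\subsection{The chiral de Rham complex}
Let $U$ be a smooth affine variety with \'etale coordinates $z_1,\dots,z_r$. The vertex superalgebra $\Och(U)$ is generated by $\cO(U)$, even fields $\gamma_i$ and odd fields $b_i,c_i$, with
$$[\gamma_i{}_\lambda\varphi]=\partial\varphi/\partial z_i,\qquad [c_i{}_\lambda b_j]=\delta_{ij}.$$
We identify it, as a vector space, with the supercommutative algebra
$$\cO(U)[\partial^{n+1}z_i,\ \partial^n\gamma_i,\ \partial^nb_i,\ \partial^nc_i\mid n\geq0]$$
of \emph{Wick symbols}, so that all $n$-th products are computed by Wick's theorem. We write $\varphi\star v$ for the product of the symbol $v$ with $\varphi\in\cO(U)$. Thus $z_i\star v=z_{i(-1)}v$.

The operator $Q=\sum_i(\gamma_ib_i)_{(0)}$ acts on symbols as the odd derivation that commutes with $\partial$ and sends $z_i\mapsto b_i$, $c_i\mapsto\gamma_i$, and $b_i,\gamma_i\mapsto 0$. By \cite[Theorems 3.7 and 4.2]{MSV}, the algebra $\Och(U)$ and the operator $Q$ do not depend on the coordinates. The generators attached to other coordinates $z'$ are
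\begin{equation}\label{eq:change}
b_i'=Qz_i',\qquad c_i'=\sum_j\frac{\partial z_j}{\partial z'_i}\,c_j,\qquad \gamma_i'=Qc_i'.
\end{equation}

For $(X,P)$ we denote the generators by $\beta_\ell=P_\ell,\gamma_\ell,b_\ell,c_\ell$, so that $\F=\Och(X)$. For $(\h^\circ,x)$ we denote them by $x_i,y_i,\psi_i,\chi_i$, and we put $\eta_i=\partial\chi_i$. Formulas in the letters $x,y,\psi,\chi,\eta$ are Wick symbols for the coordinates $x$. As the $P_\ell$ are \'etale coordinates on $\h^\circ$, we have $\F\subset\Och(\h^\circ)^\Gamma$.

For $\alpha\in\Phi_+$, the function $g_\alpha=\delta/x_\alpha$ is invariant under the reflection $s_\alpha$. The open set $U_\alpha=\{g_\alpha\neq0\}\subset\h/s_\alpha$ is \'etale over $X$.

\begin{lem}\label{lem:hartogs}
We have $\F=\Och(\h^\circ)^\Gamma\cap\bigcap_\alpha\Och(U_\alpha)$.
\end{lem}
\begin{proof}
Use Wick symbols for the coordinates $P$ on all these varieties. The coefficients of an element of the right-hand side are invariant functions on $\h^\circ$ with no pole along any reflection hyperplane. Hence they lie in $\C[\h]^\Gamma$. The other inclusion is clear.
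\end{proof}

We give the symbols on $\h^\circ$ a weight $\Delta$, a charge $m$ and a degree $R$:
$$\begin{array}{c|ccccc}
&x&y&\psi&\chi&\partial\\\hline
\Delta&1/2&1/2&1&0&1\\
m&1/2&-1/2&0&0&0\\
R&1/2&1/2&1/2&1/2&0
\end{array}$$
The weight and the charge are vertex algebra gradings, and we put $\tau=\Delta-m$. By \eqref{eq:change}, the fields $\beta_\ell,\gamma_\ell,b_\ell,c_\ell$ are homogeneous. Their weights are $\frac{p_\ell}2$, $1-\frac{p_\ell}2$, $\frac{p_\ell+1}2$, $\frac{1-p_\ell}2$, and their values of $\tau$ are $0,1,1,0$.

The degree $R$ is only a grading of vector spaces, since each contraction lowers it by one. For $a\neq0$, let $\sigma(a)$ be its component of highest degree, and let $R(a)$ be that degree. Wick's theorem gives two rules. First, $a_{(-1)}b$ equals $\sigma(a)\sigma(b)$ up to terms of degree less than $R(a)+R(b)$. Second,
\begin{equation}\label{eq:PVA}
[a_\lambda b]=\{\sigma(a)_\lambda\sigma(b)\}+\big(\text{terms of degree}<R(a)+R(b)-1\big),
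\end{equation}
where $\{\,\cdot\,_\lambda\,\cdot\,\}$ is the Poisson $\lambda$-bracket given by single contractions.

\subsection{Super screening operators}
Since $\chi_i=\sum_\ell(\partial P_\ell/\partial x_i)c_\ell$, Euler's identity gives
\begin{equation}\label{eq:Gtilde}
\tG^+:=x\cdot\eta=\partial(x\cdot\chi)-\partial x\cdot\chi=\sum_\ell\big(p_\ell\,\beta_\ell\,\partial c_\ell+(p_\ell-1)\,\partial\beta_\ell\,c_\ell\big)\in\F .
\end{equation}
The derivation $D=Q-\tG^+_{(0)}$ satisfies $D^2=\partial$ and $Dx_i=\psi_i$. So $x_i$ is the lowest component of the superfield $X_i(Z)=x_i(z)+\theta\psi_i(z)$, where $Z=(z,\theta)$.

\begin{defn}
The \emph{super screening operators} are the super residues
$$S_i=\int X_i(Z)\,dZ=\psi_{i(0)}=\Big(\sum_\ell\frac{\partial x_i}{\partial P_\ell}\,b_\ell\Big)_{(0)},\qquad 1\leq i\leq r,$$
and
$$\W=\W_\Gamma=\bigcap_{i=1}^r\Ker\big(S_i\colon\F\to\Och(\h^\circ)\big).$$
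\end{defn}

The $S_i$ are derivations that anticommute with $Q$ and $D$. So $\W$ is a graded vertex subalgebra stable under both. On symbols, $S_i=\partial/\partial\chi_i$. Hence the joint kernel $\B$ of the $S_i$ on $\Och(\h^\circ)$ has the space of symbols
$$\cS[\delta^{-1}],\qquad \cS=\C[\partial^nx_i,\partial^ny_i,\partial^n\psi_i,\partial^n\eta_i\mid n\geq0],$$
and $\W=\F\cap\B$. In particular, $\W$ contains $\tG^+$, and
\begin{equation}\label{eq:tau}
\tau\geq0\ \text{ on }\W,\qquad \W_{\tau=0}=\C[\h]^\Gamma .
\end{equation}
The algebra $\B$ consists of localized $\beta\gamma$-systems and symplectic fermions, as in the realizations on the Higgs branch proposed in \cite{BeMR}.

\section{The $N=4$ structure}\label{sec:N4}

\subsection{A chiral Calogero--Moser field}

\begin{prop}\label{prop:Theta}
The element $\Theta=y\cdot\chi-2\,w\cdot\eta$ lies in $\F$. Consequently $\W$ contains
\begin{equation}\label{eq:Jminus}
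J^-:=-\tfrac12Q\Theta=-\tfrac12\,y\cdot y+\sum_{\alpha\in\Phi_+}\Big(\frac{\partial y_\alpha}{x_\alpha}-\frac{\psi_\alpha\eta_\alpha}{x_\alpha^2}\Big),
\end{equation}
where $y_\alpha=\alpha\cdot y$, and similarly for $\psi_\alpha$ and $\eta_\alpha$.
\end{prop}
\begin{proof}
The element $\Theta$ is invariant, so by Lemma \ref{lem:hartogs} it suffices to show that $\Theta\in\Och(U_\alpha)$ for each $\alpha$. Choose the coordinates so that $x_1=x_\alpha$. Then $u=x_1^2,x_2,\dots,x_r$ are coordinates on $\h/s_\alpha$. Let $\gamma,b,c$ be the fields attached to $u$. In the Wick symbols for these coordinates,
$$\chi_1=2x_1c,\qquad y_1=Q\chi_1=2x_1\gamma+x_1^{-1}bc .$$
In the product $y_{1(-1)}\chi_1$ there are two contractions, of $\gamma$ with $x_1$ and of $b$ with $c$. We obtain
$$y_{1(-1)}\chi_1=4u\gamma c+2\,\frac{\partial x_1}{x_1}\,c-2x_1\,\partial\Big(\frac c{x_1}\Big),\qquad \frac{\eta_1}{x_1}=2\,\partial c+2\,\frac{\partial x_1}{x_1}\,c .$$
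The poles cancel in the difference:
\begin{equation}\label{eq:rank1}
y_1\chi_1-2\,\eta_1/x_1=4u\gamma c-6\,\partial c .
\end{equation}
The rest of $\Theta$ is $\sum_{j\geq2}y_j\chi_j-2\,\nabla\log g\cdot\eta$, where $g=g_\alpha$ is a unit on $U_\alpha$. It lies in $\Och(U_\alpha)$ because $x_1\eta_1=2u\,\partial c+\partial u\,c$ and
$$\nabla\log g\cdot\eta=\frac2g\frac{\partial g}{\partial u}\,x_1\eta_1+\sum_{j\geq2}\frac1g\frac{\partial g}{\partial x_j}\,\eta_j .$$
Thus $\Theta$ and $Q\Theta$ lie in $\F$. The symbol \eqref{eq:Jminus} contains no undifferentiated $\chi_i$, so $J^-\in\B$.
\end{proof}

For $q\in\C[\h]^\Gamma$, Wick's theorem gives
\begin{equation}\label{eq:CM}
J^-_{(1)}q=-\tfrac12(\nabla^2+2\,w\cdot\nabla)q=-\tfrac12\,\delta^{-1}\nabla^2(\delta q).
\end{equation}
This is the Calogero--Moser operator at coupling one \cite{OP}.

\subsection{Regularity of the leading terms}
Elements of $\W$ have poles in the coordinates $x$, as \eqref{eq:Jminus} shows. We now prove that their leading terms have none. The rank one input also follows from Adamovi\'c's description of $\W_{A_1}$ \cite{Ad}, but we give a direct argument.

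\begin{lem}\label{lem:rank1}
The weight spaces of $\W_{A_1}$ are finite-dimensional.
\end{lem}
\begin{proof}
Here $\F$ is generated by $u=x^2,\gamma,b,c$, of weights $1,0,\frac32,-\frac12$. Its weights are at least $-\frac12$. In each weight space, the elements of bounded degree in the undifferentiated variable $\gamma$ form a finite-dimensional space. Since $u_{(0)}=-\partial/\partial\gamma$, it suffices to show that some power of $u_{(0)}$, depending only on $\Delta$, kills every $a\in\W_{A_1}$ of weight $\Delta$.

There is $d$, depending only on $\Delta$, such that $u_{(j)}a=c_{(j)}a=0$ for $j\geq d$. We have $Sa=0$ and $[S,c_{(j)}]=\frac12(x^{-1})_{(j)}$. Hence $(x^{-1})_{(j)}a=0$ for $j\geq d$.

Let $\mathcal R$ be the commutative algebra generated by the modes of $x$ and $x^{-1}$, modulo the annihilator of $a$. The fields $x(t)$ and $x^{-1}(t)$ are mutually inverse elements of $\mathcal R((t))$. Their polar coefficients are nilpotent, because they lower the degree in the variables $\partial^ny$. Therefore, by the standard factorization of invertible Laurent series,
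$$x(t)=n(t)\,v(t),\qquad v(t)\in\mathcal R[[t]]^\times,\qquad n(t)^{\pm1}\in1+t^{-1}\mathcal R[t^{-1}].$$
The pole orders of $x^{-1}(t)$ and of $x(t)=u(t)x^{-1}(t)$ are at most $d$ and $2d$. So $n^{-1}$ and $n$ have degrees at most $d$ and $2d$ in $t^{-1}$.

Over $\C$, two polynomials with constant term $1$ and product $1$ both equal $1$. By the Nullstellensatz, the ideal $I$ generated by the nonconstant coefficients of $n$ satisfies $I^C=0$, where $C$ depends only on $d$. Finally $u(t)=n(t)^2v(t)^2$, so $u_{(0)}\in I$.
\end{proof}

\begin{prop}\label{prop:regular}
For every nonzero $a\in\W$ we have $\sigma(a)\in\cS^\Gamma$.
\end{prop}
\begin{proof}
Invariance is clear. Fix $\alpha$ and use the coordinates $u,x_2,\dots,x_r$ as before. For large $K$, the element $a'=g_\alpha^K\star a$ lies in $\Och(\h/s_\alpha)$. It is obtained from $a$ by applying a polynomial in $u_{(-1)},x_{2(-1)},\dots,x_{r(-1)}$. Hence $a'\in\B$ and $\sigma(a')=g_\alpha^K\sigma(a)$. In particular,
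$$a'\in\W_{A_1}\otimes\Och(\alpha^\perp).$$

The zero mode of the current $J^-$ of $\W_{A_1}$ preserves the weight and lowers the charge. By Lemma \ref{lem:rank1}, a power of it kills $a'$. By \eqref{eq:PVA}, the same power of the derivation
$$\xi=\sum_{n\geq0}\partial^ny_1\,\frac{\partial}{\partial(\partial^nx_1)}$$
kills $\sigma(a')$. But $\xi$ raises the order of any pole along $x_1=0$ by exactly one: it changes a leading term $qx_1^{-s}$ into $-s\,y_1q\,x_1^{-s-1}$. So $\sigma(a')$ and $\sigma(a)$ have no pole along $x_\alpha=0$.
\end{proof}

Filtering each weight space by $R$, we obtain the following.

\begin{cor}\label{cor:CFT}
We have $\dim\W_\Delta\leq\dim\cS^\Gamma_\Delta<\infty$ for all $\Delta$. In particular $\W$ is $\frac12\Z_{\geq0}$-graded, $\W_0=\C\vac$, $\W_{1/2}=0$ and $\dim\W_1\leq3$.
\end{cor}

\subsection{The superconformal algebra}
Under $\{\,\cdot\,_\lambda\,\cdot\,\}$, the quadratic symbols
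\begin{equation}\label{eq:free}
x\cdot x,\ \ x\cdot y,\ \ y\cdot y,\ \ x\cdot\psi,\ \ y\cdot\psi,\ \ x\cdot\eta,\ \ y\cdot\eta,\ \ L^0=\tfrac12(y\cdot\partial x-x\cdot\partial y)+\eta\cdot\psi
\end{equation}
span over $\C[\partial]$ the centerless small $N=4$ Lie conformal superalgebra $\mathfrak n$. This is its usual realization by symplectic bosons and symplectic fermions. It is generated by $x\cdot x$, $y\cdot y$, $x\cdot\psi$ and $x\cdot\eta$. The space of classes of central extensions of $\mathfrak n$ is one-dimensional \cite{KvL}. They give the small $N=4$ algebras, in which the central charge is six times the level of $\widehat{\mathfrak{sl}}_2$.

\begin{thm}\label{thm:N4}
The fields $J^+=\beta_1$, $J^-$, $G^+=Q\beta_1$ and $\tG^+$ generate a homomorphic image of the small $N=4$ algebra, with
$$k=-\tfrac12\sum_\ell(2p_\ell-1),\qquad c=6k=-3\sum_\ell(2p_\ell-1).$$
Its Virasoro element $L$ is a conformal vector of $\W$ defining the grading $\Delta$, and $J^0_{(0)}=2m$.
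\end{thm}
\begin{proof}
By \eqref{eq:PVA}, the elements of $\W$ with $R\leq1$ form a Lie conformal superalgebra. Taking the component of degree $1$ is a homomorphism to the quadratic symbols. Since $\Gamma$ fixes no nonzero vector, $\cS^\Gamma$ has no linear elements. So, by Proposition \ref{prop:regular}, the kernel of this homomorphism is $\C\vac$.

The four given fields map to generators of $\mathfrak n$. Hence each symbol in \eqref{eq:free} has a unique lift of the same weight, and these lifts define a weight-preserving central extension of $\mathfrak n$. A weight-preserving coboundary is zero, as all weights in $\mathfrak n$ are positive. Thus the lifts satisfy the small $N=4$ relations at some level $k$. We denote the lifts of $x\cdot y$, $y\cdot\psi$, $y\cdot\eta$, $L^0$ by $J^0,G^-,\tG^-,L$.

Using $w\cdot x=\nu$, Wick's theorem gives
$$[J^-{}_\lambda J^+]=-(x\cdot y-w\cdot\partial x)-\big(\tfrac r2+\nu\big)\lambda .$$
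So $J^0=x\cdot y-w\cdot\partial x$ and $k=-\frac r2-\nu=-\frac12\sum(2p_\ell-1)$. The uniqueness of the lifts now gives
\begin{gather*}
G^-=QJ^0=y\cdot\psi-\partial(w\cdot\psi),\\
L=-Q\tG^++\tfrac12\partial J^0=L^0-\tfrac12\partial(w\cdot\partial x).
\end{gather*}
The zero mode of $w\cdot\partial x$ vanishes, because the form $w\cdot dx$ is closed. So $J^0_{(0)}$, $L_{(0)}$ and $L_{(1)}$ agree with the corresponding modes of $x\cdot y$ and $L^0$, which act on $\B$ as $2m$, $\partial$ and $\Delta$.
\end{proof}

\begin{rem}
We have $G^-=\sum_\ell\gamma_\ell b_\ell$. Indeed, both sides have zero mode $Q$, so they differ by $\partial v$ with $v\in\F$. The element $v$ has $\tau=1$ and contains one more $b$ than $c$, so $v=\sum q_\ell(\beta)b_\ell$. Its weight is $\frac12$, which forces $v=0$. Together with \eqref{eq:Gtilde}, this shows that the $N=2$ subalgebra generated by $G^-$ and $\tG^+$ is given by the quadratic expressions used in \cite{BMR}.
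\end{rem}

\begin{prop}\label{prop:short}
The basic invariants can be chosen so that $\nabla^2(\delta P_\ell)=0$ for $\ell\geq2$. Then $\beta_\ell$ is a short superprimary field of weight and spin $p_\ell/2$: it is killed by $J^+_0$, $G^+_{-1/2}$, $\tG^+_{-1/2}$ and all positive modes of the $N=4$ algebra.
\end{prop}
\begin{proof}
The decomposition $\C[\h]=\Ker\nabla^2\oplus P_1\C[\h]$ is $\Gamma$-equivariant. So we can make $\delta P_\ell$ harmonic by subtracting from $P_\ell$ an invariant multiple of $P_1$. The result is again a system of basic invariants, since $p_\ell>2$.

A mode $a_s$ changes $\tau$ by $-s-m(a)$. Among the listed modes, the only even one that does not lower $\tau$ is $J^-_1$, and it kills $\beta_\ell$ by \eqref{eq:CM}. The odd ones do not raise $\tau$. The claim follows from \eqref{eq:tau}, as $\W_{\tau=0}$ is purely even.
\end{proof}

\begin{ex}
For $\Gamma=A_1$, formula \eqref{eq:rank1} gives $J^+=\frac12u$ and
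$$J^-=-2(u\gamma\gamma+b\gamma c)+3\,\partial\gamma,\qquad S=\tfrac12\int b\,u^{-1/2}\,dz .$$
Up to normalization, these are Adamovi\'c's realization at $c=-9$ and his screening operator \cite{Ad}. For the Weyl group of a simple Lie algebra $\mathfrak g$ we get $c=-3\dim\mathfrak g$. For $H_4$ we get $c=-372$.
\end{ex}

\section{Generators vs. screening operators}\label{sec:vs}

Let $\W'\subset\W$ be the vertex subalgebra generated by the $N=4$ algebra and $\beta_2,\dots,\beta_r$. We show that $\W'=\W$. Deducing generation from simplicity is an idea of Levasseur and Stafford \cite{LS}, who used it for invariant differential operators.

\begin{prop}\label{prop:socle}
Every nonzero $\W'$-submodule $M\subset\W$ contains $\vac$.
\end{prop}
\begin{proof}
The submodule $M$ is graded by $\Delta$ and $m$. Take a nonzero homogeneous $v\in M$ with $\tau(v)$ minimal, and put $q=\sigma(v)$. We first show that $\tau(v)=0$.

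For $a\in\W'$, the mode $a_{(j)}$ lowers $\tau$ when $j\geq\tau(a)$, and then it kills $v$. By \eqref{eq:PVA}, the polynomial $\{\sigma(a)_\lambda q\}$ has degree less than $\tau(a)$ in $\lambda$. We apply this to
$$\beta_\ell,\qquad J^-_{(0)}\beta_\ell,\qquad G^-_{(0)}\beta_\ell,\qquad \tG^-_{(0)}\beta_\ell .$$
These have $\tau=0,1,1,1$. Up to nonzero scalars, their leading terms are
$$P_\ell,\qquad \nabla P_\ell\cdot y,\qquad \nabla P_\ell\cdot\psi,\qquad \nabla P_\ell\cdot\eta .$$

Suppose that $q$ involves some $\partial^jy_i$, and take $j$ maximal. The coefficient of $\lambda^j$ in $\{P_\ell{}_\lambda q\}$ is
$$-\sum_i\frac{\partial P_\ell}{\partial x_i}\,\frac{\partial q}{\partial(\partial^jy_i)} .$$
It vanishes for all $\ell$, which is impossible since the Jacobian is nonzero. So $q$ is free of $y$ and its derivatives.

The other three brackets with $q$ therefore involve only the contraction with $y$, $\psi$ or $\eta$, respectively. The same argument with the coefficient of $\lambda^j$ in the first of them shows that $q$ is free of $\partial^jx_i$ for $j\geq1$. Since $\{\psi_i{}_\lambda\eta_i\}=\lambda$, the coefficients of $\lambda^{j+1}$ in the last two show that $q$ is free of $\partial^j\eta_i$ and $\partial^j\psi_i$ for $j\geq0$. Thus $q\in\C[x]$, and $\tau(v)=0$.

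By \eqref{eq:tau}, $v$ is a homogeneous invariant polynomial, of degree $p$ say. Let $M_0=M\cap\C[\h]^\Gamma$. By \eqref{eq:CM}, the space $\delta M_0$ is stable under $\nabla^2$ and under multiplication by invariants. Let $\bar v$ be the complex conjugate polynomial. Then $\delta M_0$ is stable under
$$(\operatorname{ad}\nabla^2)^p(\bar v)=2^pp!\,\bar v(\nabla).$$
The polynomial $\bar v(\nabla)(\delta v)$ is anti-invariant of degree $\nu$, so it equals $C\delta$ for a constant $C$. Applying $\delta(\nabla)$, we find
$$C\,\delta(\nabla)\delta=\overline{(\delta v)}(\nabla)(\delta v)>0 .$$
Hence $C\neq0$ and $1\in M_0$.
\end{proof}

\begin{thm}\label{thm:main}
The vertex algebra $\W_\Gamma$ is simple, and it equals $\W'$.
\end{thm}
\begin{proof}
Simplicity follows from Proposition \ref{prop:socle}. By Corollary \ref{cor:CFT}, $\W_1$ is spanned by $J^\pm$ and $J^0$, so $L_1\W_1=0$. Hence $\W_{>0}$ is a module over $\langle L_{-1},L_0,L_1\rangle$ with positive weights, and
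$$\W=\C\vac\oplus\bigoplus_{\Delta>0}\C[\partial]\otimes E_\Delta,\qquad E_\Delta=\W_\Delta\cap\Ker L_1 .$$
The same holds for $\W'$, with $E'_\Delta=E_\Delta\cap\W'$.

Let $0\neq v\in E_\Delta$. The $\W'$-submodule generated by $v$ is spanned by the vectors $a_{(n)}v$ with $a\in\W'$, and it contains $\vac$. So there is $a\in E'_{\Delta'}$, for some $\Delta'$, such that $a_\Delta v\in\W_0$ is nonzero. Since $a_{\Delta-1}v\in\W_1$, we have
$$0=L_1a_{\Delta-1}v=(\Delta'-\Delta)\,a_\Delta v .$$
Thus $\Delta'=\Delta$, and $v\mapsto(a\mapsto a_\Delta v)$ embeds $E_\Delta$ in the dual of $E'_\Delta$. These spaces are finite-dimensional, so $E_\Delta=E_\Delta'$.
\end{proof}

This completes the proof of Conjecture \ref{conj}.

\section{Zhu $C_2$-algebras}\label{sec:Zhu}

\subsection{The map to the Higgs branch}
For $a\in\B$, let $\pi(a)$ be the result of setting all odd variables and all derivatives in its symbol equal to zero. Every monomial has $R\leq\Delta$, and $\pi(a)$ is the part with $R=\Delta$. By Wick's theorem, $\pi$ kills $C_2(\B)$ and induces a homomorphism of Poisson algebras. For homogeneous $a\in\W$, the element $\pi(a)$ is either $\sigma(a)$ or $0$. So Proposition \ref{prop:regular} gives
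$$\pi\colon\overline\W\longrightarrow\C[x,y]^\Gamma=\C[\cM].$$

Let $\Gamma'$ be a parabolic subgroup, and let $g$ be the product of the $x_\alpha$ over the positive roots not belonging to $\Gamma'$. Then $U=\{g\neq0\}\subset\h/\Gamma'$ is \'etale over $X$. Put $\W(U)=\Och(U)\cap\B$.

\begin{lem}\label{lem:base}
We have $\overline{\W(U)}\simeq\cO(U)\otimes_{\cO(X)}\overline\W$, compatibly with the maps from $\overline\W$.
\end{lem}
\begin{proof}
Use the coordinates $P$. Then $\Och(U)=\cO(U)\otimes_{\cO(X)}\F$, and the $S_i$ are $\star$-linear. By flatness, $\cO(U)\otimes_{\cO(X)}\W$ is the joint kernel of the $S_i$ as maps to $\Och(U\times_X\h^\circ)$. This fiber product is a disjoint union of copies of $\h^\circ$. The group $\Gamma$ permutes them transitively and preserves the span of the $S_i$. So this kernel is $\W(U)$.

It remains to show that $C_2(\W(U))$ equals $C:=\cO(U)\star C_2(\W)$. Each mode $a_{(n)}$ is a differential operator for the action $\star$, and
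$$[a_{(n)},\beta_{\ell(-1)}]=-\sum_{j\geq0}(-1)^j(\beta_{\ell(j)}a)_{(n-1-j)} .$$
By Taylor's formula, a function can therefore be moved across $a_{(n)}$ in either direction. The new terms involve derivatives of the function and modes $a'_{(n')}$ with $n'\leq n$, where $a'\in\W$ if $a\in\W$.

This shows that $C\subset C_2(\W(U))$, and that $b_{(n)}\W(U)\subset C$ for $b\in\W$ and $n\leq-2$. Also $\partial\W(U)\subset C$, since
$$\partial(\varphi\star b)=\varphi\star\partial b+\sum_\ell\frac{\partial\varphi}{\partial P_\ell}\star\beta_{\ell(-2)}b .$$
By skew-symmetry, $a_{(n)}b\in C$ for $a\in\W(U)$, $b\in\W$ and $n\leq-2$. Moving $\varphi$ across $a_{(-2)}$ once more gives $a_{(-2)}(\varphi\star b)\in C$.
\end{proof}

\begin{cor}\label{cor:local}
Suppose that $\Ker\pi$ consists of nilpotent elements for each irreducible factor of $\Gamma'$. Then each element of $\Ker\pi\subset\overline\W$ is nilpotent over the image of $U$ in $X$.
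\end{cor}
\begin{proof}
The algebra $V=\Och(\h/\Gamma')\cap\B$ is the tensor product of the algebras $\W_{\Gamma_i}$ of the irreducible factors with the free fields $x,y,\psi,\eta$ along $\h^{\Gamma'}$. So the kernel of $\pi$ on $\overline V$ is nil. Let $a\in\W$ satisfy $\pi(a)=0$. For large $K$ and polynomial coordinates on $\h/\Gamma'$, the element $g^K\star a$ lies in $V$ and is killed by $\pi$. Since $g$ is invertible in $\overline{\W(U)}$, the class of $a$ is nilpotent there. Now apply Lemma \ref{lem:base} and the faithful flatness of $U$ over its image.
\end{proof}

\begin{thm}\label{thm:comp}
Let $A=\pi(\overline\W)$.
\begin{enumerate}
\item The map $\cM\to\Spec A$ is the normalization. It is an isomorphism in types $A_n$, $B_n$, $D_n$, $I_2(p)$.
\item $\Spec A$ is an irreducible component of the associated variety of $\W_\Gamma$. Any other component lies in $\{\delta^2=0\}$.
\end{enumerate}
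\end{thm}
\begin{proof}
(1) The Poisson algebra $A$ contains $\C[x]^\Gamma$ and $y\cdot y$. So it contains all polarizations of invariants, in particular $\C[y]^\Gamma$ and the functions $\nabla P_\ell\cdot y$. Hence $\C[\cM]$ is finite over $A$, and the two rings agree after inverting $\delta^2$. As $\cM$ is normal, it is the normalization. In the listed types, $\C[\cM]$ is generated as a Poisson algebra by $\C[x]^\Gamma$ and $\C[y]^\Gamma$ \cite{Wal,Hun}.

(2) By Corollary \ref{cor:local} with $\Gamma'$ trivial, every prime ideal not containing $\delta^2$ contains the prime ideal $\Ker\pi$. Moreover $\delta^2\notin\Ker\pi$.
\end{proof}

\subsection{Irreducibility}
We use Li's decreasing filtration $F^d$ \cite{Li}. It satisfies $F^1=C_2$ and $a_{(1)}F^d\subset F^{d-1}$. The graded algebra $\gr\W$ is generated by $\gr^0\W=\overline\W$ as a differential algebra, and $\partial$ has degree one. The count of monomials below is in the spirit of \cite{GN}.

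\begin{thm}\label{thm:irr}
Assume that $\W_{\Gamma'}$ is finitely strongly generated for every irreducible parabolic subgroup $\Gamma'\subseteq\Gamma$. Then the associated variety of $\W_\Gamma$ is $\Spec A$.
\end{thm}
\begin{proof}
We show by induction on the rank that $\Ker\pi$ is nil. By Corollary \ref{cor:local} for the proper parabolic subgroups, its elements are nilpotent away from the origin of $X$, and in particular where $J^+\neq0$. So the image $\mathfrak t$ of $\Ker\pi$ in the reduced Poisson algebra $\overline\W_{\mathrm{red}}$ satisfies $J^+\mathfrak t=0$.

Since $\mathfrak t$ is $\mathfrak{sl}_2$-stable, also $J^0\mathfrak t=0$. Take $t\in\mathfrak t$ and bracket the relation $J^0t=0$ with any $a$. Multiplying by $t$ gives $t^2\{J^0,a\}=0$. Thus $\mathfrak t$ is killed by every element of nonzero charge. In particular $\mathfrak t$ has only charge zero, so it is a trivial $\mathfrak{sl}_2$-module.

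Suppose that $\mathfrak t\neq0$. Choose an even homogeneous $\mathfrak{sl}_2$-invariant $u\in\W$ lifting a nonzero element of $\mathfrak t$. Choose a homomorphism $\epsilon\colon\overline\W\to\C$ with $\epsilon(u)\neq0$. Then $\epsilon$ kills all elements of nonzero charge.

Take finitely many homogeneous generators of $\overline\W$, with charges at most $m_0$, where $m_0\geq1$. Those of nonzero charge are nilpotent in $(\gr\W)[u^{-1}]$. So are all their derivatives, as the characteristic is zero. A monomial of degree $d$ that is nonzero in this ring therefore has at most $C$ charged factors $\partial^ja$ with $j<2m_0$, for some constant $C$. It has at most $d/2m_0$ other charged factors. Its charge is thus at most $Cm_0+d/2$.

Fix an integer $M>2Cm_0$. Then each element of $\gr^d\W$ of charge $M$ with $d\leq M$ is killed by a power of $u$. Applying this for $d=0,\dots,M$, we find $K$ with
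$$v=(u_{(-1)})^K(J^+_{(-1)})^M\vac\in F^{M+1}.$$
Hence $(J^-_{(1)})^Mv\in F^1$, and $\epsilon$ kills this vector.

On the other hand, the modes of $J^-$ commute and $J^-_{(0)}u=0$. So the iterated commutators of $J^-_{(1)}$ with $u_{(-1)}$ are the operators $((J^-_{(1)})^ju)_{(-1)}$. For $j>0$ they multiply by elements of nonzero charge. Therefore
\begin{align*}
\epsilon\big((J^-_{(1)})^Mv\big)&=\epsilon(u)^K\,\epsilon\big((J^-_{(1)})^M(J^+_{(-1)})^M\vac\big)\\
&=\epsilon(u)^K\,M!\,k(k-1)\cdots(k-M+1).
\end{align*}
This is nonzero because $k<0$, a contradiction.
\end{proof}

\begin{ex}
For $\Gamma=A_1$, Theorem \ref{thm:main} says that $\W_\Gamma$ is the simple small $N=4$ algebra at $c=-9$, which is finitely strongly generated. Theorem \ref{thm:irr} recovers its known associated variety $\C^2/\{\pm1\}$. In types $B_n$, $D_n$ and $I_2(p)$, the same theorem reduces the prediction that the associated variety is $\cM$ to finite strong generation.
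\end{ex}

\end{document}
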